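\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PM}{\mathbf{PM}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{Integral Weight Complexes for Arithmetic Varieties}
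\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section*{Introduction}

In this paper we construct weight complexes with integer coefficients for schemes of finite type over $\Z$, starting from resolution of singularities over finite fields. Weight complexes were introduced by Gillet and Soul\'e, with integer coefficients over a field of characteristic zero \cite{GS1} and with rational coefficients for arithmetic varieties \cite{GS2}. The denominators in \cite{GS2} are the degrees of de Jong's alterations.

The later theory has the same limitation. H\'ebert \cite{Hebert} and Bondarko \cite{Bo3} placed the rational construction in the framework of weight structures, using the finiteness theorem of Cisinski and D\'eglise \cite{CD}. Gabber's refinement of de Jong's theorem allows one to invert only the residue characteristics \cite{Bo2,Kelly,BI,BL}. Over $\Spec\Z$, however, every prime is a residue characteristic. Resolution of arithmetic varieties would remove the difficulty, but to our knowledge it is available only up to dimension three \cite{CP}.

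We show that resolution in mixed characteristic is not needed. We use only the following condition:
\begin{itemize}
\item[(R)] for every prime $p$ and every integral projective scheme $X$ over $\F_p$, there is a proper birational morphism $X'\to X$ with $X'$ regular.
\end{itemize}
Nothing is assumed about the centres, the exceptional divisor or the functoriality of $X'\to X$. A proof of resolution over perfect fields of any positive characteristic, formalized in Lean, has recently been released anonymously; see \cite[Remark 2]{PS} and the introduction of \cite{Zhang}. We have not checked that proof, so we keep (R) as an explicit hypothesis.

Call a separated scheme of finite type over $\Z$ an \emph{arithmetic scheme}. For such a scheme $X$, let $\D(X)$ be the category of modules over the motivic spectrum $KGL_X$, which represents homotopy $K$-theory. No integer is inverted. Let $\one_X$ be its unit, and let $\omega_X=a^!\one$ for $a:X\to\Spec\Z$. The object $\omega_X$ represents the $G$-theory of $X$.

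Fix an arithmetic scheme $S$. We say that an object of $\D(S)$ is a \emph{pure $K_0$-motive} if it is a direct summand both of some $f_*\one_Y$ and of some $g_*\omega_Z$, with $f:Y\to S$ and $g:Z\to S$ proper. Thus a pure motive is a piece of a proper scheme for which Poincar\'e duality holds. We write $\PM_S$ for the additive category of pure $K_0$-motives. Its groups of morphisms are direct summands of the groups $G_0(Y\times_SZ)$.

\begin{thm}\label{main}
Assume {\rm (R)}. There is a covariant functor $X\mapsto h(X)$, from arithmetic $S$-schemes and proper morphisms to the homotopy category of bounded complexes in $\PM_S$, with the following properties:
\begin{itemize}
\item[{\rm i)}] $h(X)$ is homotopy equivalent to a complex in homological degrees $0,\dots,\dim X$.
\item[{\rm ii)}] If $X$ and $Y$ are regular and proper over $S$, then $h(X)$ and $h(Y)$ lie in degree zero and $\Hom(h(X),h(Y))=G_0(X\times_SY)$.
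\item[{\rm iii)}] A closed subscheme $Z\subset X$ gives a distinguished triangle
$$h(Z)\to h(X)\to h(X\setminus Z)\to h(Z)[1].$$
\item[{\rm iv)}] For each $P\in\PM_S$ there is an integer $N\geq1$ such that $N\cdot\mathrm{id}_P$ factors through $h(Y)$ for some regular projective $S$-scheme $Y$.
\end{itemize}
\end{thm}

By ii) and iv), after tensoring with $\Q$ the objects of $\PM_S$ are cut out of regular projective schemes by $K_0$-correspondences, as in \cite{GS2}.

\begin{cor}\label{euler}
Assume {\rm (R)}. Every arithmetic $S$-scheme $X$ has a class $\chi_c(X)\in K_0(\PM_S)$. It is the class of the pure motive $h(X)$ when $X$ is regular and proper over $S$, and $\chi_c(X)=\chi_c(Z)+\chi_c(X\setminus Z)$ for $Z\subset X$ closed.
\end{cor}

These results come from integral forms of the finiteness and duality theorems for motives. Let $\D_c(X)\subset\D(X)$ be the subcategory of constructible objects.

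\begin{thm}\label{six}
Assume {\rm (R)}. On arithmetic schemes:
\begin{itemize}
\item[{\rm i)}] the six operations $f^*$, $f_*$, $f_!$, $f^!$, $\otimes$, $\underline{\Hom}$ preserve constructible objects;
\item[{\rm ii)}] $D_X=\underline{\Hom}(-,\omega_X)$ satisfies $D_XD_X\simeq\mathrm{id}$ on $\D_c(X)$;
\item[{\rm iii)}] $\D_c(X)$ has a bounded weight structure whose heart is $\PM_X$.
\end{itemize}
\end{thm}

The geometric input is a weak form of local uniformization, which can be carried from characteristic $p$ to mixed characteristic.

\begin{thm}\label{val}
Assume {\rm (R)}. Every homomorphism from a finitely generated ring to a valuation ring factors through a finitely generated regular ring.
\end{thm}

For valuation rings containing $\Q$ this goes back to Zariski, and for perfect valuation rings of characteristic $p$ it is known without (R); see \cite{AD}. The idea that local uniformization is enough for finiteness and duality is due to Gabber \cite{ILO}.

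We do not prove resolution of singularities in mixed characteristic. Nor do we prove that one may always take $N=1$ in Theorem~\ref{main}~iv), which would follow from it. So $\PM_S$ might be larger than the category generated by regular projective schemes.

The paper has five sections. In the first we show that the conclusion of Theorem~\ref{val} is preserved by composition of valuations. In the second we prove that theorem. An ultrapower reduces it to a spherically complete valuation ring $V$ of rank one. The ring $V/p$ is then self-injective, and this lets us deform it to a valuation ring of characteristic $p$ (Proposition~\ref{twin}). Resolution is applied there, and the result is brought back to $V$ by successive dilatations.

The third section deduces a vanishing criterion for functors satisfying cdh descent, and the fourth uses it to prove finiteness and duality. In the last section we build the weight structure by gluing, identify its heart by a flattening argument, and define the weight complexes.

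\medskip
\noindent{\bf Conventions.}
\begin{itemize}
\item A finitely generated ring is a finitely generated $\Z$-algebra. Its regular locus is open.
\item The \emph{centre} of a homomorphism $B\to V$ to a valuation ring is the inverse image of the maximal ideal of $V$.
\item A \emph{modification} of an integral scheme is a proper birational morphism to it from an integral scheme.
\item From \S3 on, all schemes other than spectra of valuation rings are arithmetic, and (R) is assumed.
\end{itemize}

\section{Dilatations}

\subsection{Ind-regular valuation rings}

\begin{defn}
A valuation ring $V$ is \emph{ind-regular} if every homomorphism $A\to V$, with $A$ finitely generated, factors through a finitely generated regular ring.
\end{defn}

It is enough to factor $A\to V$ through a finitely generated ring which is regular at the centre. Indeed, after inverting one element outside the centre, that ring becomes a regular domain.

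\begin{lemma}\label{equal}
Assume {\rm (R)}. A valuation ring containing a field is ind-regular.
\end{lemma}

\begin{proof}
We may suppose that $A\subset V$. If $V\supset\F_p$, apply (R) to a projective closure of $\Spec A$. By the valuative criterion, $\Spec V\to\Spec A$ lifts to the resolution, and so to an affine open subset of it. If $V\supset\Q$, the same argument with Hironaka's theorem \cite{Hironaka} factors $A\otimes\Q\to V$ through a smooth $\Q$-algebra, and we spread out over some $\Z[1/n]$.
\end{proof}

\subsection{Dilatation along a regular subscheme}

The next lemma is a variant of the smoothing arguments of N\'eron and Elkik \cite{BLR,Elkik}.

\begin{lemma}\label{dil}
Let $B$ be a finitely generated ring, $I\subset B$ an ideal and $h\in B\setminus I$. Suppose that $B[1/h]$ is regular, that $C=B/I$ is a regular domain, and that the quotient $N$ of $I/I^2$ by its $h$-power torsion is projective over $C$. Set
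$$B_m=B[I/h^m]\subset B[1/h],\qquad I_m=h^{-m}IB_m .$$
Then for $m$ large, $B_m$ is regular at every prime containing $I_m$.
\end{lemma}

\begin{proof}
The map $C\to B_m/I_m$ is onto. It is injective, because its composite with $B_m/I_m\to C[1/h]$ is. So $B_m/I_m=C$, and $g\mapsto g/h^m$ is a surjection $I\to I_m/I_m^2$.

Choose $e$ such that $h^e$ kills the $h$-power torsion of $I/I^2$, and take $m\geq e$. If $g\in I$ and $h^eg\in I^2$, then
$$g/h^m=h^{m-e}\cdot(h^eg/h^{2m})\in I_m^2 .$$
Hence $N$ surjects onto $I_m/I_m^2$.

Let $r$ be the rank of $N$. Since $h\notin I_m$ and $B_m[1/h]=B[1/h]$ is regular, the prime $I_m$ has height $r$. If $\fn\supset I_m$ is prime, the local ring $(B_m)_\fn$ therefore has dimension at least $r+\dim C_\fn$. Its maximal ideal is generated by that many elements, so it is regular.
\end{proof}

\begin{lemma}\label{conormal}
Let $V$ be an ind-regular valuation ring, $B$ a finitely generated ring and $B\to V$ a homomorphism. Let $h\in B$ have nonzero image in $V$, and suppose that $B[1/h]$ is regular. Then $B\to V$ factors through a ring $C=B[x_1,\dots,x_n]/I$ such that $(B[x],I,h)$ satisfies the hypotheses of Lemma~\ref{dil}.
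\end{lemma}

\begin{proof}
First factor $B\to V$ through a regular domain $C_0=B[y]/I_0$, and put $N_0=I_0/I_0^2$. The module $N_0[1/h]$ is projective, say of rank $r$. So the torsion-free quotient of $N_0\otimes V$ is isomorphic to $V^r$. The surjection $N_0\otimes V\to V^r$ is defined over a finitely generated $C_0$-algebra. Using ind-regularity again, we obtain a factorization $C_0\to C\to V$, with $C$ a finitely generated regular domain, and a surjection $N_0\otimes C\to C^r$. Its kernel is $h$-power torsion.

Write $C=C_0[z]/J=B[y,z]/I$. As $C_0[z]$ and $C$ are regular, $J/J^2$ is projective, say of rank $s$. The sequence
$$N_0\otimes C\to I/I^2\to J/J^2\to0$$
is exact, and becomes short exact when $h$ is inverted. Thus $I/I^2$ modulo $h$-power torsion has rank $r+s$ and is locally generated by $r+s$ elements. Since $C$ is a domain, this module is projective.
\end{proof}

\subsection{Composite valuations}

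The following is the analogue for ind-regularity of the reduction of local uniformization to rank one \cite{NS}.

\begin{prop}\label{composite}
Let $\fp$ be a prime of a valuation ring $V$. If $V_\fp$ and $V/\fp$ are ind-regular, then so is $V$.
\end{prop}

\begin{proof}
Given $A\to V$, factor $A\to V_\fp$ through a regular ring $R$ generated over $A$ by $r_1,\dots,r_k$. Choose $v\in V\setminus\fp$ which multiplies the images of all the $r_i$ into $V$. Let $h$ be an indeterminate, and let $B\subset R[h]$ be the $A$-subalgebra generated by $h,hr_1,\dots,hr_k$. Then $B[1/h]=R[h,h^{-1}]$ is regular, and $h\mapsto v$ defines an $A$-algebra map $B\to V$.

Apply Lemma~\ref{conormal} to $B\to V/\fp$, and lift the images of the $x_i$ to $V$. This gives a map $B[x]\to V$ sending $I$ into $\fp$. Since $v^{-m}\fp=\fp$, it extends to $B[x][I/h^m]$, and its centre contains $I_m$. For $m$ large, this ring is regular at the centre by Lemma~\ref{dil}.
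\end{proof}

\section{Valuation rings of mixed characteristic}

\subsection{Changing the characteristic}

A valuation ring $V$ of rank one is \emph{spherically complete} if every decreasing sequence of balls $a_n+b_nV$, with $b_n\neq0$, has a common point. Such a ring is complete, hence henselian. In this subsection and the next, $V$ is spherically complete of rank one and of mixed characteristic $(0,p)$. We write $\fm$ for its maximal ideal and $\bar V=V/pV$. We first recall a classical fact.

\begin{lemma}\label{inj}
$\bar V$ is injective as a module over itself.
\end{lemma}

\begin{proof}
We check Baer's criterion. An ideal $\mathfrak a\subset\bar V$ is an increasing union of ideals $a_n\bar V$, where $a_n\in V$ divides $p$. A linear map $\mathfrak a\to\bar V$ is given on $a_n\bar V$ by multiplication by some $c_n\in V$, which is unique modulo $p/a_n$. The balls $c_n+(p/a_n)V$ decrease, and multiplication by a common point extends the map to $\bar V$.
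\end{proof}

The next statement is familiar for discrete valuation rings with perfect residue field \cite{Deligne} and for perfectoid fields \cite{Scholze}.

\begin{prop}\label{twin}
Suppose that $p=\pi\pi'$ with $\pi,\pi'\in\fm$. Then there are a valuation ring $W$ of characteristic $p$ and an element $t\in W$ such that $W$ is $t$-adically complete and $W/tW\simeq\bar V$.
\end{prop}

\begin{proof}
We construct $W$ as a flat deformation of $\bar V$ over $\F_p[[t]]$. The first order term has to be chosen with care.

Let $\OO$ be the ring of integers of a completed algebraic closure of the fraction field of $V$, and let $\OO^\flat$ be its tilt. Compatible systems of $p$-power roots of $\pi$ and $\pi'$ define elements $\varpi,\varpi'\in\OO^\flat$. Put $t=\varpi\varpi'$. Then $\OO^\flat/t\simeq\OO/p$, and $\varpi,\varpi'$ reduce to $\pi,\pi'$ \cite[Lemma 3.4]{Scholze}.

By Lemma~\ref{inj}, the inclusion $\bar V\subset\OO/p$ has a $\bar V$-linear retraction $\rho$. Let $E\subset\OO^\flat/t^2$ be the inverse image of $\bar V$. Multiplication by $t$ identifies $\OO/p$ with the kernel of $E\to\bar V$, and $t\ker\rho$ is an ideal of $E$. Set
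$$W_2=E/(t\ker\rho).$$
The kernel of $W_2\to\bar V$ is a free $\bar V$-module with basis $t$. So $W_2$ is a flat deformation of $\bar V$ over $\F_p[t]/t^2$, and $t=\varpi\varpi'$ in $W_2$.

The obstruction to extending a flat deformation from $\F_p[t]/t^n$ to $\F_p[t]/t^{n+1}$ lies in $\Ext^2(L,\bar V)$, where $L$ is the cotangent complex of $\bar V$ over $\F_p$ \cite[III.2.1]{Illusie}. By Lemma~\ref{inj} this group is $\Hom(H_2(L),\bar V)$. Gabber and Ramero proved that the cotangent complex of an extension of valuation rings has $H_i=0$ for $i\geq2$ and has torsion-free $H_1$ \cite[Theorem 6.5.8]{GR}. Since
$$L=L_{V/\Z_{(p)}}\otimes^L_VV/pV,$$
we get $H_2(L)=0$. So $W_2$ extends to all orders.

In the limit we obtain a $t$-adically complete ring $W$, without $t$-torsion, with $W/t=\bar V$. It is local. Lift $\varpi$ and $\varpi'$ to $W$, and multiply $\varpi'$ by a unit so that $t=\varpi\varpi'$.

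It remains to see that $W$ is a valuation ring. Let $a\in W\setminus\varpi W$. Its image in $\bar V$ is not divisible by $\pi$, so it divides $\pi$. Thus $\varpi=ac+\varpi\varpi'd$ for some $c,d$. As $1-\varpi'd$ is a unit, $a$ divides $\varpi$. Since $V$ has rank one, a power of $\varpi$ lies in $tW$, so $W$ is $\varpi$-adically separated. Hence every nonzero element of $W$ has the form $\varpi^na$ with $a\mid\varpi$. In particular it divides a power of $t$, and $W$ is a domain.

Finally, let $a$ and $b$ divide $\varpi$. After exchanging them if necessary we have $b\in aW+tW=aW$. It follows that of any two nonzero elements of $W$, one divides the other.
\end{proof}

\subsection{Successive approximation}

Assume (R), and suppose again that $p=\pi\pi'$ with $\pi,\pi'\in\fm$. By a \emph{chart} we mean a smooth $\Z$-algebra $P$, with elements $X,Y\in P$ and a homomorphism $\phi:P\to V$ sending $X,Y$ to $\pi,\pi'$. Morphisms of charts respect these data. Put
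$$\xi=p-XY\in\ker\phi .$$
Let $\fn$ be the centre of $\phi$. Since $P_\fn/p$ is regular, $p$ does not lie in $\fn^2P_\fn$, whereas $XY$ does. Therefore \emph{$P/\xi P$ is regular at the centre, for every chart $P$.}

\begin{lemma}\label{approx}
Let $P$ be a chart, $f\in\ker\phi$ and $n\geq1$. There is a morphism of charts $P\to P'$ with $f\in(X^n,\xi)P'$.
\end{lemma}

\begin{proof}
If $f=Xf_1+\xi g$ in some chart, then $\phi(f_1)=0$. So by induction it suffices to treat $n=1$.

Take $W$ and $t$ from Proposition~\ref{twin}. As $P/p$ is smooth over $\F_p$, the map $P/p\to\bar V=W/t$ lifts to $\psi:P/p\to W$. We have $\psi(f)\in tW$ and $\psi(X)\notin tW$, so $\psi(X)$ divides $\psi(f)$. Thus $\psi$ extends to $(P/p)[T]/(f-XT)$. By Lemma~\ref{equal} it factors as
$$P/p\to C\to W,$$
with $C$ smooth over $\F_p$ and $f\in XC$.

Write $C=P[z_1,\dots,z_k]/J$. Extend $\phi$ to $P[z]$ by lifting to $V$ the images of the $z_i$ in $W/t=\bar V$. Then $\phi(J)\subset pV$, so $\phi$ extends to
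$$P'=P[z][J/p]\subset P[z][1/p].$$
This is the dilatation of a smooth $\Z$-scheme along a smooth subscheme of its fibre at $p$, so it is smooth \cite[3.2, Proposition 3]{BLR}. Finally $f\in XP[z]+J$, whence $f\in(X,p)P'=(X,\xi)P'$.
\end{proof}

\begin{prop}\label{spherical}
Assume {\rm (R)}. A spherically complete valuation ring $V$ of rank one and mixed characteristic is ind-regular.
\end{prop}

\begin{proof}
If $\fm=pV$, then $\Z_{(p)}\to V$ is a regular map of noetherian rings, and $V$ is a filtered colimit of smooth $\Z$-algebras by N\'eron--Popescu desingularization \cite{Popescu}. Otherwise choose $\pi\in\fm\setminus pV$ and put $\pi'=p/\pi\in\fm$.

Let $A\subset V$ be generated by $\alpha_1,\dots,\alpha_r$. Its fraction field is generated over $\Q$ by a transcendence basis and one more element, all of which may be taken in $V$. So we have a map $\Z[x_1,\dots,x_d,y]\to V$ with principal kernel $(f)$, under which $f_y=\partial f/\partial y$ has nonzero image. We also have polynomials $a_i$ and $b\notin(f)$ with $\alpha_i=a_i/b$. Thus
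$$A\subset\Z[x,y,1/b]/(f).$$
Since $V$ has rank one, there are $k\geq1$ and $\epsilon\in V$ with $bf_y\epsilon=\pi^k$.

Consider the chart $\Z[X,Y,x,y,e,u_1,\dots,u_r]$, with $e\mapsto\epsilon$ and $u_i\mapsto\alpha_i$. By Lemma~\ref{approx} it maps to a chart $P$ in which
$$f,\qquad bu_i-a_i,\qquad bf_ye-X^k$$
all lie in $(X^{2k+1},\xi)$. Let $R$ be the henselization of $P/\xi P$ at the centre. It is a regular local ring, with a local homomorphism to $V$. In $R$, the element $bf_y$ divides $X^k$, and $b$ divides each $a_i$.

We now correct $y$. Taylor's formula gives an identity in $R[w]$:
$$f(x,y+X^{k+1}w)=f_yX^{k+1}\bigl(c+w+\delta w^2g(w)\bigr).$$
Here $\delta=X^{k+1}/f_y$ lies in the maximal ideal of $R$, and $c=f/(f_yX^{k+1})\in R$ maps to $0$ in $V$. By Hensel's lemma, the last factor has a root $w$ in the maximal ideal of $R$. Its image in $V$ satisfies $w(1+\delta wg(w))=0$, so it is zero.

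Put $y'=y+X^{k+1}w$. Then $f(x,y')=0$, and $y'$ and $y$ have the same image in $V$. As $X^{k+1}\in bXR$, the element $b(x,y')$ is $b$ times a unit, and it divides each $a_i(x,y')$. So the substitution $y\mapsto y'$ defines a map $\Z[x,y,1/b]/(f)\to R[1/b]$ which carries $A$ into $R$. The composite $A\to R\to V$ is the inclusion. Finally, $A\to R$ factors through an \'etale $(P/\xi P)$-algebra, and that algebra is regular at the centre.
\end{proof}

\subsection{The general case}

We reduce to the preceding case by cutting an ultrapower into three pieces. This device comes from the model theory of valued fields; see for instance \cite{JK}.

\begin{proof}[Proof of Theorem~\ref{val}]
By Lemma~\ref{equal} we may suppose that $V$ has mixed characteristic $(0,p)$. Let $V^*$ be the ultrapower of $V$ for a nonprincipal ultrafilter on $\mathbb N$. It is a valuation ring, and
$$\fq=\bigcap_np^nV^*\quad\subset\quad\fp=\sqrt{pV^*}$$
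are prime ideals. The rings $V^*_\fq$ and $V^*/\fp$ contain fields. The ring $\tilde V=V^*_\fp/\fq$ has rank one and mixed characteristic.

We claim that $\tilde V$ is spherically complete. Take a strictly decreasing sequence of balls $a_n+b_n\tilde V$, and lift $a_n$ and $b_n$ to $V^*_\fp$. Then $b_{n+1}/b_n\in\fp$. So for $m>n$,
$$a_m-a_{n+1}\in b_{n+1}V^*_\fp\subset b_nV^*.$$
Thus any finite number of the conditions $z\in a_{n+1}+b_nV^*$ can be met in the fraction field of $V^*$. An ultrapower is countably saturated, so some $z$ meets all of them. It lies in $V^*_\fp$, and its image in $\tilde V$ belongs to every ball. This proves the claim.

By Lemma~\ref{equal}, Proposition~\ref{spherical} and two applications of Proposition~\ref{composite}, the ring $V^*$ is ind-regular. Given $A\to V$, factor $A\to V^*$ through a finitely generated regular ring $R$. An $A$-algebra map out of $R$ is a solution of a finite system of polynomial equations with coefficients in $A$. This system has a solution in $V^*$, so it has one in $V$.
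\end{proof}

\section{Descent}

Let $X$ be an arithmetic scheme. Consider a functor, covariant or contravariant, from arithmetic $X$-schemes to a stable $\infty$-category. We say that it \emph{satisfies descent} if it sends the empty scheme to zero, and sends Nisnevich squares and abstract blow-up squares to cartesian squares. This property is preserved by composition with exact functors of either variance.

\begin{thm}\label{descent}
Let $F$ be a covariant or contravariant functor from arithmetic $X$-schemes to spectra which satisfies descent. If $F(Y)=0$ for all regular $Y$, then $F=0$.
\end{thm}

\begin{proof}
If $F$ is covariant, compose it with Brown--Comenetz duality. This is exact and takes nonzero spectra to nonzero spectra. So we may suppose that $F$ is contravariant, that is, a cdh sheaf.

Over a noetherian scheme of finite dimension, a cdh sheaf of spectra is zero as soon as its stalks at henselian valuation rings are zero \cite[\S2.4]{EHIK}. The stalk at $\Spec V\to X$ is the filtered colimit of the spectra $F(\Spec A)$, over the factorizations $\Spec V\to\Spec A\to X$ with $A$ finitely generated. By Theorem~\ref{val}, each term of this system maps to a term which is zero.
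\end{proof}

\begin{cor}\label{compact}
Let $M$ be a covariant or contravariant functor from arithmetic $X$-schemes to a presentable stable $\infty$-category, and suppose that $M$ satisfies descent. If $M(Y)$ is zero (resp.\ compact) for all regular $Y$, then it is zero (resp.\ compact) for all $Y$.
\end{cor}

\begin{proof}
For the first assertion, apply the theorem to $\Map(N,M(Y))$ for each object $N$. For the second, apply it to
$$\Cone\Bigl(\bigoplus_\lambda\Map(M(Y),N_\lambda)\to\Map\bigl(M(Y),\bigoplus_\lambda N_\lambda\bigr)\Bigr)$$
for each family of objects $(N_\lambda)$.
\end{proof}

\section{Finiteness and duality}

\subsection{Review of $K$-motives}

We regard $\D(X)$ as a stable $\infty$-category, and write $\Hom$ for morphisms in its homotopy category. The following facts do not depend on (R).

\begin{itemize}
\item[(K1)] The categories $\D(X)$ have the six operations, with the usual base change, projection and localization theorems \cite{Ayoub}, \cite[\S13.3]{CD}. For $f$ smooth, $f^!\simeq f^*$, by orientation and Bott periodicity.
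\item[(K2)] The constructible objects are the compact ones. They form the thick subcategory generated by the $f_*\one_Y$ with $f:Y\to X$ projective, and they are preserved by $f^*$, $f_!$ and $\otimes$ \cite[\S4.2]{CD}.
\item[(K3)] $\Map(\one_X,\one_X)=KH(X)$ \cite{Cisinski}. Also $\Map(\one_X,\omega_X)=G(X)$, compatibly with proper direct images \cite{Jin}.
\item[(K4)] If $X$ is regular, the class $[\OO_X]:\one_X\to\omega_X$ is an isomorphism. This is absolute purity \cite[Theorem 13.6.3]{CD}.
\end{itemize}

Given $f:Y\to X$ and $g:Z\to X$, base change and (K3) yield
\begin{equation}\label{hom}
\Hom(f_!\one_Y,\,g_*\omega_Z[n])=G_{-n}(Y\times_XZ),
\end{equation}
which is zero for $n>0$. We also have the formal identities $D_Xf_!=f_*D_Y$ and $D_Yf^*=f^!D_X$.

As $f:Y\to X$ varies, $f_*\one_Y=f_*f^*\one_X$ is contravariant in $Y$, and $f_!\omega_Y=f_!f^!\omega_X$ is covariant. Both functors satisfy descent, by localization and base change; compare \cite[\S3.3]{CD}.

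\subsection{Constructibility and biduality}

\begin{prop}\label{fin}
For every morphism $f:Y\to X$, the objects $f_*\omega_Y$ and $f_*\one_Y$ are constructible.
\end{prop}

\begin{proof}
If $Y$ is regular, then $f_!\omega_Y\simeq f_!\one_Y$ is constructible. By Corollary~\ref{compact}, $f_!\omega_Y$ is constructible for every $Y$.

Now choose a compactification $\bar f:\bar Y\to X$ of $f$, with boundary $g:Z\to X$. Localization gives a triangle
\begin{equation}\label{loc}
g_*\omega_Z\to\bar f_*\omega_{\bar Y}\to f_*\omega_Y .
\end{equation}
Since $g$ and $\bar f$ are proper, the first two terms are constructible. Hence so is the third.

In particular $f_*\one_Y\simeq f_*\omega_Y$ is constructible for regular $Y$. By Corollary~\ref{compact} again, $f_*\one_Y$ is constructible for every $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{six} {\rm i)} and {\rm ii)}]
By Proposition~\ref{fin}, direct images take the generators in (K2) to constructible objects. So does $D_X$, because $D_X(f_*\one_Y)=f_*\omega_Y$ for $f$ proper. Hence these functors preserve constructibility.

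For $f:Y\to X$ put
$$M(Y)=f_*\Cone(\one_Y\to D_Y\omega_Y)=\Cone\bigl(f_*\one_Y\to D_X(f_!\omega_Y)\bigr).$$
The second expression shows that $M$ is a contravariant functor satisfying descent. The first, with (K4), shows that it vanishes on regular schemes. So $M(X)=0$ by Corollary~\ref{compact}. In other words, $\one_X\simeq D_XD_X\one_X$ for every $X$. Duality commutes with proper direct images, so biduality holds for the generators in (K2), and therefore on all of $\D_c(X)$.

Finally, for constructible $M$ and $N$ we now have $f^!M=D_Yf^*D_XM$ and $\underline{\Hom}(M,N)=D_X(M\otimes D_XN)$. Both are constructible.
\end{proof}

\section{Weight complexes}

\subsection{The weight structure}

Recall from \cite{Bo1} that a \emph{weight structure} on a triangulated category consists of two classes, the objects of weight $\leq0$ and those of weight $\geq0$. Shifting by $[n]$ raises weights by $n$. The axioms are:
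\begin{itemize}
\item both classes are closed under direct summands, the first under $[-1]$ and the second under $[1]$;
\item $\Hom(A,B)=0$ if $A$ has weight $\leq0$ and $B$ has weight $\geq1$;
\item every object $M$ lies in a triangle $A\to M\to B$ with $A$ and $B$ of these weights.
\end{itemize}
The structure is \emph{bounded} if each object has weight $\geq-n$ and $\leq n$ for some $n$. Its \emph{heart} consists of the objects of weight zero.

We shall use the following theorem of Bondarko \cite[4.3.2 and 5.2.2]{Bo1}. Let $H$ be a class of objects, closed under finite sums, with $\Hom(H,H[n])=0$ for $n>0$. Then the thick subcategory $\langle H\rangle$ has a bounded weight structure whose heart consists of the summands of objects of $H$. Its objects of weight $\leq0$ (resp.\ $\geq0$) are obtained by extensions and summands from the $H[n]$ with $n\leq0$ (resp.\ $n\geq0$).

\begin{defn}\label{weights}
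An object of $\D_c(X)$ has \emph{weight $\leq0$} if it is obtained by extensions and summands from objects $f_!\one_Y[-n]$, with $f:Y\to X$ and $n\geq0$. An object $N\in\D_c(X)$ has \emph{weight $\geq0$} if $\Hom(f_!\one_Y,N[n])=0$ for all $f$ and all $n>0$.
\end{defn}

The first two axioms are clear, and both classes are closed under extensions. The functors $f_!$ and $f^*$ preserve weight $\leq0$. By adjunction and Theorem~\ref{six}~i), the functors $f^!$ and $f_*$ preserve weight $\geq0$. By \eqref{hom}, each $g_*\omega_Z$ has weight $\geq0$.

Let $H_X$ be the class of objects $f_*\one_Y$ with $Y$ regular and proper over $X$. By (K4) they have weight zero and are self-dual. In particular Bondarko's theorem applies to $H_X$.

\begin{lemma}\label{generic}
Let $X$ be nonempty and $M\in\D_c(X)$. There is a nonempty open subset $j:U\to X$ such that $j^*M\in\langle H_U\rangle$.
\end{lemma}

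\begin{proof}
We may suppose that $X$ is integral and, by (K2), that $M=f_*\one_Y$ with $f$ projective. We use induction on the dimension of the generic fibre of $f$. The case of an empty fibre is trivial.

After shrinking $X$, every component of $Y$ dominates $X$. Each has a modification with regular generic fibre. This follows from \cite{Hironaka} if the function field of $X$ has characteristic zero, and from (R) otherwise. Shrinking $X$ again, we make the disjoint union $Y'$ of these modifications regular. The map $Y'\to Y$ is part of an abstract blow-up square whose other two vertices have generic fibres of smaller dimension. Descent and the induction hypothesis finish the proof.
\end{proof}

The next argument is the gluing procedure of \cite{BBD}, adapted to weights in \cite{Bo1,BI}. It applies here because $j_*$ and $i^!$ preserve constructibility.

\begin{prop}\label{ws}
Definition~\ref{weights} gives a bounded weight structure on $\D_c(X)$. The functor $D_X$ exchanges weight $\leq0$ and weight $\geq0$.
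\end{prop}

\begin{proof}
We use noetherian induction on $X$. Given $M$, choose $j:U\to X$ as in Lemma~\ref{generic}, and let $i:Z\to X$ be the complement.

There is a triangle $A\to j^*M\to B$ with $A$ of weight $\leq0$ and $B$ of weight $\geq1$. Let $M_1$ be the fibre of $M\to j_*B$. By induction there is a similar triangle $A'\to i^*M_1\to B'$. Let $M_2$ be the fibre of $M_1\to i_*B'$. Then $j^*M_2=A$ and $i^*M_2=A'$, so $M_2$ has weight $\leq0$ by localization. The cone of $M_2\to M$ is an extension of $j_*B$ by $i_*B'$, so it has weight $\geq1$. This proves the third axiom.

The objects $j^*M$, $i^*M$ and $i^!M$ have bounded weights. The two localization triangles show that $M$ does too.

Since $D_X(f_!\one_Y)=f_*\omega_Y$, duality sends weight $\leq0$ to weight $\geq0$. Conversely, suppose that $M$ has weight $\geq0$. By orthogonality, $j^*M$ then has weight $\geq0$ inside $\langle H_U\rangle$. The objects of $H_U$ are self-dual, so $j^*D_XM$ has weight $\leq0$. By induction, so has $i^*D_XM=D_Zi^!M$. Hence $D_XM$ has weight $\leq0$.
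\end{proof}

\subsection{Pure motives}

Negative weights can be killed by blowing up. This is a consequence of the method of Kerz and Strunk \cite{KS}. The link between weights and negative $K$-groups is studied in \cite{BL}.

\begin{lemma}\label{flat}
Let $Y$ be integral and let $A\in\D_c(Y)$ have weight $\leq-1$. For any map $A\to\one_Y$ there is a modification $s:Y'\to Y$ such that the composite $A\to s_*\one_{Y'}$ is zero.
\end{lemma}

\begin{proof}
We show that $\varinjlim_{Y'}\Hom(s^*A,\one_{Y'})=0$. By Chow's lemma we may suppose that $Y$ and all the $Y'$ are quasi-projective over $\Z$. The vanishing is preserved by extensions and summands in $A$. After stratifying and compactifying, it therefore suffices to treat $A=f_*\one_T[-n]$, where $T$ is closed in $\PP=\PP^r_Y$ and $n\geq1$.

For $W$ smooth and quasi-projective over $Y$, put
$$\overline K(W)=\varinjlim_{Y'}K(W\times_YY'),\qquad\overline{KH}(W)=\varinjlim_{Y'}KH(W\times_YY').$$
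By (K1) and (K3), the group in question is $\pi_{-n}$ of the fibre of
$$\overline{KH}(\PP)\to\overline{KH}(\PP\setminus T).$$

Kerz and Strunk proved that, for a smooth quasi-projective scheme over a reduced quasi-projective base, each class in negative $K$-theory is killed by a projective birational base change \cite[Proposition 5]{KS}. So $\overline K(W)$ is connective. It follows that $\overline{KH}(W)=|\overline K(W\times\Delta^\bullet)|$ is connective, and that $\overline K_0(W)\to\overline{KH}_0(W)$ is onto.

It remains to show that $\overline K_0(\PP)\to\overline K_0(\PP\setminus T)$ is onto. A vector bundle on $(\PP\setminus T)\times_YY'$ extends to a coherent sheaf on $\PP^r_{Y'}$. By \cite{RG}, its strict transform under a suitable modification $Y''\to Y'$ is flat over $Y''$. It is then a perfect complex on $\PP^r_{Y''}$, and it extends the pull back of the bundle.
\end{proof}

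\begin{lemma}\label{extend}
Let $j:U\to X$ be open, with complement $i:Z\to X$. Let $M$ have weight $\leq0$ and $N$ weight $\geq0$.
\begin{itemize}
\item[{\rm 1)}] Every map $j^*M\to j^*N$ extends to a map $M\to N$.
\item[{\rm 2)}] A map $M\to N$ which is zero over $U$ factors through $i_*P$, for some $P$ of weight zero.
\end{itemize}
\end{lemma}

\begin{proof}
Localization gives an exact sequence
$$\Hom(i^*M,i^!N)\to\Hom(M,N)\to\Hom(j^*M,j^*N)\to\Hom(i^*M,i^!N[1]).$$
The last group is zero, which proves 1). For 2), choose a triangle $A\to i^*M\to P$ with $A$ of weight $\leq-1$ and $P$ of weight $\geq0$. Then $P$ also has weight $\leq0$, and every map $i^*M\to i^!N$ factors through $P$.
\end{proof}

The next proposition completes the proof of Theorem~\ref{six}.

\begin{prop}\label{heart}
An object of $\D_c(X)$ has weight zero if and only if it belongs to $\PM_X$.
\end{prop}

\begin{proof}
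Objects of $\PM_X$ clearly have weight zero. Let $P$ have weight zero. By duality, it suffices to show that $P$ is a summand of $f_*\one_Y$ for some proper $f$. We use noetherian induction on $X$.

Choose $j:U\to X$ as in Lemma~\ref{generic}. Then $j^*P$ lies in the heart of $\langle H_U\rangle$, so it is a summand of the direct image of $\one_{Y_U}$, with $Y_U$ regular and proper over $U$. Compactify each component of $Y_U$ over $X$. We get a proper map $f:Y\to X$, where $Y$ is a disjoint union of integral schemes and $f^{-1}(U)=Y_U$. Let $u:Y_U\to Y$ be the inclusion and $k$ the inclusion of its complement.

We first extend $\one_{Y_U}$ to an object of weight zero on $Y$. Choose a triangle $A\to k^!u_!\one\to B$, with $A$ of weight $\leq-1$ and $B$ of weight $\geq0$. Set
$$Q=\Cone(k_*A\to u_!\one).$$
It has weight $\leq0$. It also has weight $\geq0$, because $u^*Q=\one$ and $k^!Q=B$.

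By Lemma~\ref{flat}, there is a map $s:Y'\to Y$, which is a modification over each component, such that $u_!\one\to\one_Y\to s_*\one_{Y'}$ vanishes on $k_*A$. It therefore factors through a map $Q\to s_*\one_{Y'}$.

Over $Y_U$ this map has a retraction. Indeed, over $Y_U$ the composite
$$\one\to s_*\one\to s_*\omega\to\omega\simeq\one$$
is given by the class $s_*[\OO]\in K_0(Y_U)$. That class has rank one, so it equals $1$ locally, and the composite is an isomorphism.

Put $f'=fs$. By Lemma~\ref{extend}~1), the inclusion $j^*P\to j^*f_*Q$ extends to $X$. Composing, we get a map $\alpha:P\to f'_*\one_{Y'}$ which has a retraction over $U$. By the same lemma, this retraction extends to $\beta:f'_*\one_{Y'}\to P$. Now $\mathrm{id}_P-\beta\alpha$ is zero over $U$, so it factors through $i_*P'$, with $P'$ of weight zero on $X\setminus U$. Hence $P$ is a summand of $f'_*\one_{Y'}\oplus i_*P'$, and the induction hypothesis applies to $P'$.
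\end{proof}

\begin{prop}\label{length}
For every $f:X\to S$, the object $f_*\omega_X$ has weight $\geq0$ and $\leq\dim X$.
\end{prop}

\begin{proof}
The lower bound has been noted. We first show, by induction on $d=\dim X$, that $\one_X$ has weight $\geq-d$. Let $A$ have weight $\leq-d-1$, and take a map $a:A\to\one_X$. Applying Lemma~\ref{flat} to the components of $X$, we find a disjoint union $s:X'\to X$ of modifications of them such that $a$ becomes zero in $s_*\one_{X'}$.

Complete $s$ to an abstract blow-up square, with centre $i:Z\to X$ and inverse image $e:E\to X$, both of dimension less than $d$. By descent, the fibre of $\one_X\to s_*\one_{X'}$ is the fibre of $i_*\one_Z\to e_*\one_E$. By induction it has weight $\geq-d$. Since $a$ factors through it, $a=0$, as required.

By duality, $\omega_X$ has weight $\leq d$. This proves the proposition for $f$ proper. In general, choose a compactification in which $X$ is dense. Its boundary has dimension less than $d$, and we conclude by \eqref{loc}.
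\end{proof}

\subsection{Weight complexes of arithmetic schemes}

A stable $\infty$-category with a bounded weight structure has an exact functor to the homotopy category of bounded complexes in its heart. This functor is the identity on the heart, and it takes an object with weights between $a$ and $b$ to a complex in homological degrees $a,\dots,b$, up to homotopy \cite{Bo1,Sosnilo}. By Theorem~\ref{six} we thus have an exact functor
$$\tau:\D_c(S)\to K^b(\PM_S).$$

\begin{proof}[Proof of Theorem~\ref{main}]
For $f:X\to S$, define
$$h(X)=\tau(f_*\omega_X).$$
A proper $S$-morphism $q:X'\to X$ gives a counit $q_*\omega_{X'}\to\omega_X$, and these make $h$ a functor. Property i) is Proposition~\ref{length}. Property ii) follows from (K4) and \eqref{hom}. Property iii) is the image under $\tau$ of a localization triangle.

To prove iv), write $\mathrm{id}_P$ as a composite
$$P\overset{\alpha}{\longrightarrow}f_*\one_Y\overset{\beta}{\longrightarrow}P$$
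with $f$ proper, and write $P$ as a summand of $g_*\omega_Z$. By Chow's lemma and \cite{dJ}, there is a proper surjection $q:Y'\to Y$ with $Y'$ regular and projective over $S$. By \eqref{hom}, the map
$$\Hom((fq)_*\one_{Y'},P)\to\Hom(f_*\one_Y,P)$$
is a direct summand of the direct image $G_0(Y'\times_SZ)\to G_0(Y\times_SZ)$. The direct image by a proper surjection has torsion cokernel, as one sees by induction on the dimension of supports. So some multiple $N\beta$ factors through $h(Y')$, and then so does $N\cdot\mathrm{id}_P$.
\end{proof}

Corollary~\ref{euler} follows, with $\chi_c(X)$ the alternating sum of the classes of the terms of $h(X)$.

\begin{remark}
If $q$ is an envelope, the direct image on $G_0$ is onto, and the proof of iv) gives $N=1$. So if $S$ is a scheme over $\F_p$, or if resolution holds for all proper $S$-schemes, then $\PM_S$ consists exactly of the summands of the motives of regular proper $S$-schemes.
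\end{remark}

\end{document}
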